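# A p-adic analogue of Pfister's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kochen and Roquette solved the p-adic analogue of Hilbert's 17th problem. We prove that their representation of integral-valued rational functions can be given by one formula that depends only on p and the number of variables, and not on the degree. This is the p-adic counterpart of Pfister's theorem on sums of $2^d$ squares. It follows from a geometric theorem: for each $d$ there is a single smooth hypersurface without $\mathbb Q_p$-points that contains every smooth projective $d$-dimensional variety without $\mathbb Q_p$-points. We also deduce that, in each dimension, one finite embedding problem detects the existence of p-adic points.

## 1. Introduction

### Previous results

A *p-valuation* on a field $F$ of characteristic 0 is a valuation with residue field $\mathbb F_p$ for which $v(p)$ is the least positive value. Let $R_p(F)$ be the intersection of all p-valuation rings of $F$, with $R_p(F)=F$ if there are none. This ring is the p-adic analogue of the cone of totally positive elements. For $F=\mathbb Q_p(X_1,\dots,X_d)$ it consists of the rational functions whose values on $\mathbb Q_p^d$, where defined, lie in $\mathbb Z_p$.

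The role of squaring is played by the Kochen operator
$$\gamma(x)=\frac1p\cdot\frac{x^p-x}{(x^p-x)^2-1}.$$
Kochen [Koc] and Roquette [R] proved
$$R_p(F)=\Big\{\frac{a}{1+pb}\;:\;a,b\in\mathbb Z_{(p)}[\gamma(F)],\ 1+pb\ne0\Big\};\tag{1}$$
see [PR, §6] and [ADF, §2.1]. Volkweis Leite and Prestel [VP] continued the analogy with a p-adic version of Stone's representation theorem. Aschenbrenner and Srhir [AS] extended Kochen's theorem to power series. None of these results bounds the complexity of $a$ and $b$ in (1).

In the real case, Pfister [Pf] proved that every totally positive element of a field of transcendence degree $d$ over a real closed field is a sum of $2^d$ squares. Benoist [Be] proved a version for fields of formal power series.

Anscombe, Dittmann and Fehm [ADF] introduced the *p-Pythagoras number* $\pi_p(F)$, which measures the complexity needed in (1). They proved that it is bounded on number fields and has bounded growth in finite extensions. It is also bounded on pseudo p-adically closed fields, by a result of Grob [ADF, Example 2.5]. To my knowledge these are the best previous results, and finiteness was not known even for $\mathbb Q_p(X)$.

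### New results

**Theorem A.** *For every prime $p$ and every $d\ge0$ there are an integer $n$ and polynomials $P,Q\in\mathbb Z_{(p)}[Y_1,\dots,Y_n]$ such that*
$$R_p(F)=\left\{\frac{P(\gamma(g_1),\dots,\gamma(g_n))}{1+p\,Q(\gamma(g_1),\dots,\gamma(g_n))}\;:\;g_1,\dots,g_n\in F,\ \text{where defined}\right\}$$
*for each of the following fields $F$:*

1. *every field of transcendence degree at most $d$ over a p-adically closed field, or more generally over a henselian valued field of mixed characteristic $(0,p)$;*
2. *the fraction field of every henselian noetherian local domain of characteristic 0 and dimension at most $d+1$ whose residue field is p-adically closed or has characteristic $p$.*

*In particular, $\pi_p(F)$ is bounded in terms of $p$ and $d$.*

Examples are $\mathbb Q_p(X_1,\dots,X_d)$ and the fraction fields of $\mathbb Z_p[[X_1,\dots,X_d]]$ and $\mathbb Q_p[[X_1,\dots,X_{d+1}]]$. On all these fields the canonical divisibility relation $b\in aR_p(F)$ is therefore given by one existential formula. For the rings $C(X,\mathbb Q_p)$ this is [VP, Proposition 4.7].

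The underlying geometric theorem holds in the following setting, which we fix for the whole paper. Let $O$ be a discrete valuation ring of characteristic 0, with uniformizer $\pi$ and finite residue field $\mathbb F_q$ of characteristic $p$. Write $pO=\pi^eO$ and $K=\operatorname{Frac}O$. Let $\hat O$ and $\hat K$ be the completions.

A *$\pi$-valuation* on a field $F\supseteq K$ is a valuation whose ring $O_v$ contains $O$, has maximal ideal $\pi O_v$, and has residue field $\mathbb F_q$.

Call $F$ *$d$-admissible* if there is a henselian local ring $A$, with $O\subseteq A\subseteq F$ and $\pi\in\mathfrak m_A$, such that every valuation ring of $F$ dominating $A$ has residue field of transcendence degree at most $d$ over $A/\mathfrak m_A$. For $O=\mathbb Z_{(p)}$, the fields in Theorem A are $d$-admissible (Lemma 7).

**Theorem B.** *For every $d\geq 0$ there is a smooth, geometrically integral projective hypersurface $H=\{\Phi=0\}$ over $K$, with $H(\hat K)=\emptyset$, that has the following properties.*

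*(a) A projective $\hat K$-scheme $X$ of dimension at most $d$ has no $\hat K$-point if and only if it admits a morphism to $H_{\hat K}$. If $X$ is smooth, the morphism can be taken to be a closed immersion.*

*(b) A $d$-admissible field $F$ has no $\pi$-valuation if and only if $H(F)\ne\emptyset$.*

Thus $\Phi$ plays the part of the sum of $2^d+1$ squares in Pfister's theory.

Koenigsmann [Koe] proved that a smooth complete variety $X$ over a p-adic field $k$ has a rational point if and only if the map of absolute Galois groups $G_{k(X)}\to G_k$ splits. See [Po] and [St] for refinements. We show that one finite group, independent of $X$, suffices to test this.

**Theorem C.** *Let $k$ be a finite extension of $\mathbb Q_p$ and let $d\ge 0$. There are a finite Galois extension $L/k$ and a surjection of finite groups $\Gamma\to\operatorname{Gal}(L/k)$ with the following property. A smooth projective integral $k$-variety $X$ of dimension at most $d$ has no $k$-point if and only if $G_{k(X)}\to\operatorname{Gal}(L/k)$ lifts to a continuous homomorphism $G_{k(X)}\to\Gamma$.*

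Our bounds are very large. We do not treat function fields over $\mathbb Q$, and we do not decide whether some field has $\pi_p=\infty$ (compare [ADF, Question 2.6]).

### Method

Pfister's proof uses the Tsen–Lang theorem. Ours uses the fact, discovered by Arkhipov and Karatsuba [AK], that p-adic fields are *not* $C_i$ for any $i$. There are systems of $M$ forms of degree $O(M)$, in exponentially many variables, with no nontrivial p-adic zero.

On the other hand, a count of Tsen–Lang type shows that polynomially many variables suffice to make a linearized system of such degrees solvable over any $d$-dimensional projective scheme. We construct equations that reduce to the anisotropic system near rational points and to the linear system away from them. Hensel's lemma then solves them.

## 2. The universal equations

The first lemma is a simple form of the idea of Arkhipov and Karatsuba; see also [LM] and [Br]. For a tuple $w=(w_1,\dots,w_s)$ put
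$$D_m=(q-1)m,\qquad S_m(w)=\sum_i w_i^{D_m}.$$

**Lemma 1.** *Let $M\geq 1$ and $s<p^{M/e}$. If $w\in\hat O^s$ has a unit coordinate, then $S_m(w)\not\equiv0\pmod{\pi^M}$ for some $m$ with $M\le m<2M$.*

*Proof.* The class of $T$ is a unit in $\mathbb Z[T]/(T-1)^M$. Hence there is a polynomial $\varphi=\sum_{m=M}^{2M-1}c_mT^m\in\mathbb Z[T]$ with $\varphi\equiv1 \pmod{(T-1)^M}$.

Modulo $\pi^M$, the value $\varphi(w_i^{q-1})$ is 1 if $w_i$ is a unit and 0 otherwise. So $\sum_m c_mS_m(w)\equiv s'$, where $s'$ is the number of unit coordinates. Since $1\le s'<p^{M/e}$, the integer $s'$ is not divisible by $\pi^M$. ∎

Fix $d$, and put
$$N=(d+1)^2,\qquad r=\binom{2d+1}{d},\qquad \Delta(a,b)=a^qb-ab^q,\qquad \wp(a)=\Delta(a,1)=a^q-a.$$
Take variables $Z=(Z_0,\dots,Z_N)$ and $W=(W_1,\dots,W_r)$. For an integer $M\ge1$ define the following.

- $\mathcal P$ is the set of products of $2M+2$ of the forms $\Delta(Z_i,Z_j)$, $i<j$, with repetition allowed. These products have degree $\delta=(2M+2)(q+1)$.
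- $\mathcal M_m$ is the set of monomials of degree $D_m-1$ in $W$.
- $\Lambda$ is the set of quadruples $(l,m,h,\mu)$ with $0\le l\le N$, $M\le m<2M$, $h\in\mathcal P$ and $\mu\in\mathcal M_m$.

We have
$$|\Lambda|\le (N+1)\,M\,(2M+3)^{N(N+1)/2}\,(2qM)^r,$$
which is polynomial in $M$. We may therefore fix $M$ such that
$$r+|\Lambda|<p^{M/e}.\tag{2}$$

Take further variables $Y=(Y_\lambda)_{\lambda\in\Lambda}$. Let $\mathcal V\subseteq\mathbb P^N_O\times\mathbb P_O^{r+|\Lambda|-1}$, with coordinates $Z$ and $(W,Y)$, be defined by the bihomogeneous equations
$$\pi^{M+2}\,Z_l^{\delta}\,S_m(W,Y)=\sum_{h\in\mathcal P}\ \sum_{\mu\in\mathcal M_m}h(Z)\,\mu(W)\,Y_{l,m,h,\mu}\qquad(0\le l\le N,\ M\le m<2M).\tag{3}$$

**Lemma 2.** $\mathcal V(\hat K)=\emptyset$.

*Proof.* Represent a point by tuples $z$ and $(w,y)$ over $\hat O$, each with a unit coordinate. Every $\Delta(z_i,z_j)$ is divisible by $\pi$, so the right side of (3) is divisible by $\pi^{2M+2}$. Choosing $l$ with $z_l$ a unit gives $\pi^M\mid S_m(w,y)$ for all $M\le m<2M$. This contradicts Lemma 1 and (2). ∎

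## 3. Constructing morphisms to $\mathcal V$

Consider the following condition on an $O$-scheme $\mathcal X$:

$$(*)\qquad\text{for every closed point $x$ there is $g_x\in\mathcal O_{\mathcal X,x}$ with $\pi\in\wp(g_x)^2\,\mathcal O_{\mathcal X,x}$.}$$

**Proposition 3.** *Let $A$ be a henselian local $O$-algebra with $\pi\in\mathfrak m_A$. Let $\mathcal X$ be a closed subscheme of a projective space over $A$. Suppose that $\mathcal X$ satisfies $(*)$ and that its closed fibre has dimension at most $d$. Then there is an $O$-morphism $\mathcal X\to\mathcal V$.*

*Proof.* Write $\mathcal X=\operatorname{Proj}B$, where $B$ is a graded quotient of a polynomial ring over $A$ in finitely many variables of degree 1. We may replace $B$ by a Veronese subring at any time. All closed points of $\mathcal X$ lie in the closed fibre.

We use two standard facts about such graded rings. Both follow by clearing denominators on finitely many affine charts, and neither needs a noetherian hypothesis.

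- **(P1)** If a homogeneous element $a$ lies in a homogeneous ideal $I$ locally at every closed point, then $aB_n\subseteq I$ for all large $n$.
- **(P2)** If $t\in B_1$ and $\sigma$ is a global function on $\operatorname{Proj}B$, then $t^n\sigma$ comes from $B_n$ for all large $n$.

By graded Noether normalization, there are $d+1$ homogeneous elements of $B/\mathfrak m_AB$, of equal positive degree, with no common zero on the closed fibre. Lift them and pass to a Veronese subring. We obtain $t_0,\dots,t_d\in B_1$ with no common zero on $\mathcal X$. By (P1), there is $c$ such that
$$B_{n+1}=\sum_j t_jB_n\qquad(n\ge c).\tag{4}$$
In particular $B$ is finite over $A[t_0,\dots,t_d]$. For each closed point $x$ choose an index $j(x)$ such that $t_{j(x)}$ does not vanish at $x$.

**Step 1.** *There are $z_0,\dots,z_N\in B$, of equal positive degree and with no common zero, such that the ideal sheaf $J$ generated by the $\Delta(z_i,z_j)$ satisfies $\pi\in J^2$.*

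Let $\mathcal T\subseteq\mathcal X$ be the closed subscheme defined by $\pi$ and all $\Delta(t_i,t_j)$. Since $\Delta(a,b)=b\wp(a)-a\wp(b)$, its ideal on the chart $t_j\ne0$ is generated by $\pi$ and the $\wp(t_i/t_j)$.

The same equations cut out in $\mathbb P^d_A$ a disjoint union of copies of $\operatorname{Spec}A/\pi A$, indexed by $\mathbb P^d(\mathbb F_q)$. Thus $\mathcal T$ is finite over $A$. As $A$ is henselian, $\mathcal T$ is the disjoint union of the schemes $\operatorname{Spec}\mathcal O_{\mathcal T,x}$, over its finitely many closed points $x$.

Let $\sigma_j$ be the function on $\mathcal T$ that equals $g_x$ on the components with $j(x)=j$ and vanishes on the others. By (P2) applied to $\mathcal T$, for large $b$ there is $u\in B_b$ restricting to $\sum_jt_j^b\sigma_j$. Take for $z_0,\dots,z_N$ the element $u$ and the $(d+1)^2$ elements $t_it_j^{b-1}$.

Let $x$ be a closed point, and put $j=j(x)$. Since $t_j^b$ is one of the $z$'s, the stalk $J_x$ contains $\wp(u/t_j^b)$ and all $\wp(t_i/t_j)$. If $J_x$ is the unit ideal, there is nothing to prove.

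Otherwise $x\in\mathcal T$, and $u/t_j^b\equiv g_x$ modulo $J_x+(\pi)$. Hence $\wp(g_x)\in J_x+(\pi)$. By $(*)$,
$$\pi\in(J_x+(\pi))^2\subseteq J_x^2+\pi\mathfrak m_x .$$
Since $1+\mathfrak m_x$ consists of units, $\pi\in J_x^2$. This proves Step 1.

Pass to a Veronese subring so that the $z_l$ have degree 1, and rename $t_j^b$ as $t_j$. Then (4) still holds for a suitable $c$. The ideal sheaf $J^{2M+2}$ contains $\pi^{M+1}$ and is generated by the $h(z)$ with $h\in\mathcal P$. So (P1) gives, for all large $\beta$ and all $l$,
$$\pi^{M+1}z_l^\delta B_\beta\subseteq\sum_{h\in\mathcal P}h(z)B_\beta.\tag{5}$$

**Step 2.** *There are $\beta$ satisfying (5) and elements $w_1,\dots,w_r\in B_\beta$ with no common zero such that*
$$B_{\beta D}=\sum_{\deg\mu=D-1}\mu(w)B_\beta\qquad\text{for every }D\ge1,\tag{6}$$
*where $\mu$ runs over monomials.*

Put $\beta=(d+1)b$ with $b\ge c$ large. Let $w_1,\dots,w_r$ be the monomials of degree $d+1$ in $t_0^b,\dots,t_d^b$. They have no common zero.

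By (4), $B_{2\beta}$ is the sum of the modules $t^\alpha B_b$ with $|\alpha|=(2d+1)b$. For such a multi-index,
$$\sum_{j=0}^d\lfloor\alpha_j/b\rfloor>(2d+1)-(d+1)=d,$$
so $t^\alpha$ is divisible by some $w_i$. Thus $B_{2\beta}=\sum_iw_iB_\beta$. Since $B$ is generated in degree 1, (6) follows by induction on $D$.

**Step 3.** *Solving the equations.*

Combining (5) and (6), we get
$$\pi^{M+1}z_l^\delta B_{\beta D_m}\subseteq\sum_{h\in\mathcal P}\sum_{\mu\in\mathcal M_m}h(z)\mu(w)B_\beta.\tag{7}$$
Choose generators $\omega_1,\dots,\omega_k$ of the $A$-module $B_\beta$. Introduce unknowns $U=(U_{\lambda,i})$ and set $y_\lambda(U)=\sum_iU_{\lambda,i}\,\omega_i$.

The expression $S_m(w,y(U))$ is a polynomial in $U$ with coefficients in $B_{\beta D_m}$. Applying (7) to each coefficient gives polynomials $G_{\lambda,i}\in A[U]$ such that, for all $l$ and $m$,
$$\pi^{M+1}z_l^\delta S_m(w,y(U))=\sum_{h,\mu}h(z)\mu(w)\sum_iG_{(l,m,h,\mu),i}(U)\,\omega_i.\tag{8}$$

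Consider the square system
$$U_{\lambda,i}=\pi\,G_{\lambda,i}(U)\qquad(\lambda\in\Lambda,\ 1\le i\le k).$$
Modulo $\mathfrak m_A$ it has the solution $U=0$, and its Jacobian matrix is the identity. Since $A$ is henselian, it has a solution in $A$. Let $y$ be the corresponding tuple in $B_\beta$.

Multiplying (8) by $\pi$ shows that $(z;w,y)$ satisfies (3). Neither the $z_l$ nor the $w_i$ have a common zero. These elements therefore define a morphism $\mathcal X\to\mathcal V$. ∎

## 4. Models satisfying $(*)$

The next lemma uses blow-ups in the manner of Néron's smoothening process.

**Lemma 4.** *Suppose that $O$ is complete. Every projective $K$-scheme $X$ with $X(K)=\emptyset$ has a flat projective model over $O$ that satisfies $(*)$.*

*Proof.* Start with the schematic closure $\mathcal X$ of $X$ in a projective space over $O$. The inverse limit of the finite sets $\mathcal X(O/\pi^k)$ is $\mathcal X(O)=\emptyset$. So these sets are empty for large $k$.

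Let $\Sigma$ be the finite set of points of $\mathcal X$ with residue field $\mathbb F_q$, with its reduced structure. Let $\mathcal X'$ be the blow-up along $\Sigma$. It is again a flat projective model of $X$.

*Claim: if $k\ge2$ and $\mathcal X(O/\pi^{k+1})=\emptyset$, then $\mathcal X'(O/\pi^k)=\emptyset$.*

Suppose that $s:\mathcal O_{\mathcal X',x'}\to O/\pi^k$ is a local $O$-homomorphism. Then $x'$ lies over some $x\in\Sigma$. The ideal $\mathfrak m_x\mathcal O_{\mathcal X',x'}$ has a generator $g$, and $\pi=gh$ for some $h$. If $h$ were a nonunit, applying $s$ would give $\pi\in(\pi^2)$ in $O/\pi^k$, which is false. So $\mathfrak m_x\mathcal O_{\mathcal X',x'}=(\pi)$.

Write a neighbourhood of $x$ as $\operatorname{Spec}O[T_1,\dots,T_n]/(f_j)$, with $x=(\pi,T_1,\dots,T_n)$. In $\mathcal O_{\mathcal X',x'}$ we have $T_i=\pi T_i'$ for suitable $T_i'$. Since $f_j(0)\in\pi O$, we can write $f_j(\pi T)=\pi f_j'(T)$ with $f'_j\in O[T]$. Flatness gives $f_j'(T')=0$.

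Lift $s(T_i')$ to $a_i\in O$. Then $f_j(\pi a)=\pi f_j'(a)\equiv0\pmod{\pi^{k+1}}$ for all $j$. This contradiction proves the claim.

After finitely many blow-ups we may thus assume that $\mathcal X(O/\pi^2)=\emptyset$. Then $\pi\in\mathfrak m_x^2$ for every $x\in\Sigma$. Otherwise, the quotient of $\mathcal O_{\mathcal X,x}/\mathfrak m_x^2$ by a complement of $\mathbb F_q\pi$ in $\mathfrak m_x/\mathfrak m_x^2$ would be $O/\pi^2$.

Blow up $\Sigma$ once more, and let $x'$ be a closed point of the result. Suppose its residue field is $\mathbb F_q$. Then it lies over some $x\in\Sigma$, and a generator $g$ of $\mathfrak m_x\mathcal O_{\mathcal X',x'}$ satisfies $g^2\mid\pi$. As $g$ is a nonunit, $\wp(g)$ is a unit multiple of $g$, so $(*)$ holds at $x'$. If the residue field is larger, choose $g$ with residue outside $\mathbb F_q$. Then $\wp(g)$ is a unit, and $(*)$ holds again. ∎

**Lemma 5.** *If $F$ is $d$-admissible and has no $\pi$-valuation, then $\mathcal V(F)\ne\emptyset$.*

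*Proof.* Let $A$ be as in the definition of admissibility. Let $\Omega$ be the set of valuation rings of $F$ dominating $A$.

For every $O_v\in\Omega$ there is $g\in O_v$ with $\wp(g)\ne0$ and $\pi/\wp(g)^2\in O_v$. Indeed, if the residue field is larger than $\mathbb F_q$, take $g$ with residue outside $\mathbb F_q$. Otherwise, since $v$ is not a $\pi$-valuation, there is $a$ with $0<v(a)<v(\pi)$. One of $g=a$ and $g=\pi/a$ then satisfies $0<2v(g)\le v(\pi)$, and $v(\wp(g))=v(g)$.

The Zariski space of valuation rings of $F$ containing $A$ is quasi-compact, and $\Omega$ is closed in it. Hence there are finitely many pairs $g_i$, $g_i'=\pi/\wp(g_i)^2$, for $1\le i\le k$, such that every $O_v\in\Omega$ contains both members of some pair.

Let $\mathcal X$ be the reduced closure of the image of
$$(g_1,g_1',\dots,g_k,g_k'):\operatorname{Spec}F\longrightarrow(\mathbb P^1_A)^{2k}.$$
It is integral and projective over $A$, and its local rings are subrings of $F$.

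Let $x$ be a point of the closed fibre. By Chevalley's extension theorem, $\mathcal O_{\mathcal X,x}$ is dominated by some $O_v\in\Omega$. So the residue field at $x$ has transcendence degree at most $d$ over $A/\mathfrak m_A$. The closed fibre therefore has dimension at most $d$.

Choose $i$ with $g_i,g_i'\in O_v$. Since $g_i$ defines a morphism $\mathcal X\to\mathbb P^1_A$, either $g_i\in\mathcal O_{\mathcal X,x}$ or $g_i^{-1}\in\mathfrak m_x$. Domination excludes the second possibility. The same argument applies to $g_i'$. Hence $(*)$ holds.

Proposition 3 now gives $\operatorname{Spec}F\to\mathcal X\to\mathcal V$. ∎

## 5. Proof of Theorem B

**Lemma 6.** *A projective $K$-scheme $V$ with $V(\hat K)=\emptyset$ embeds as a closed subscheme in a smooth, geometrically integral projective hypersurface $H$ over $K$ with $H(\hat K)=\emptyset$.*

*Proof.* Let $V\subseteq\mathbb P^a$, with $a\geq1$, be defined by forms $f_1,\dots,f_s$ of a common degree $k$ in $T_0,\dots,T_a$. Put $n=s+a+1$. The form $\nu=\sum_{i=0}^{n-1}\pi^iX_i^n$ is anisotropic over $\hat K$, because its nonzero terms have distinct valuations. Therefore
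$$\Phi_0(T,U)=\nu(f_1,\dots,f_s,U_0^k,\dots,U_a^k)$$
is also anisotropic over $\hat K$.

Consider $\Phi=\Phi_0+\sum_{i=0}^aU_iG_i$, where the $G_i(T,U)$ are forms of degree $nk-1$. The hypersurface $\{\Phi=0\}\subseteq\mathbb P^{2a+1}$ contains $V$, placed in the linear space $\{U=0\}$.

For general $G_i$ this hypersurface is smooth away from $\{U=0\}$, by Bertini's theorem. It is also smooth along $\{U=0\}\cong\mathbb P^a$. There the derivatives $\partial\Phi/\partial U_i$ are $a+1$ general forms, so they have no common zero.

Anisotropy over $\hat K$ is an open condition on the coefficients, since $\mathbb P^{2a+1}(\hat K)$ is compact. Choose the $G_i$ over $K$, general and $\pi$-adically small. The resulting hypersurface is smooth of positive dimension, hence geometrically integral. ∎

Apply Lemma 6 to $V=\mathcal V_K\times\mathbb P^{2d+1}_K$, which has no $\hat K$-point by Lemma 2. This defines $H=\{\Phi=0\}$. We scale $\Phi$ to have coefficients in $O$.

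*Proof of (a).* If $X$ maps to $H_{\hat K}$, it has no $\hat K$-point. Conversely, suppose that $X(\hat K)=\emptyset$. The closed fibre of a flat projective model has dimension at most $d$. So Lemma 4 over $\hat O$ and Proposition 3 with $A=\hat O$ give a morphism $X\to\mathcal V_{\hat K}$.

Pair it with any morphism $X\to\mathbb P^{2d+1}_{\hat K}$ to obtain $X\to H_{\hat K}$. If $X$ is smooth, the second morphism can be chosen to be a closed immersion, and then so is the pair.

*Proof of (b).* If $F$ is $d$-admissible and has no $\pi$-valuation, then $H(F)\neq\emptyset$ by Lemma 5. The converse holds without admissibility:
$$H(F)=\emptyset\quad\text{for every field $F\supseteq K$ that has a $\pi$-valuation $v$.}\tag{9}$$
Indeed, by compactness there is $k$ such that $\Phi$ has no zero modulo $\pi^k$ with a unit coordinate. The map $O/\pi^k\to O_v/\pi^kO_v$ is an isomorphism. A nontrivial zero over $F$ could be scaled into $O_v$ with one coordinate equal to 1, and reducing it would give a contradiction. ∎

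## 6. Proof of Theorem A

**Lemma 7.**

*(a) An extension of transcendence degree $t$ of a $d$-admissible field is $(d+t)$-admissible.*

*(b) A field with a henselian valuation ring dominating $O$ is $0$-admissible.*

*(c) Let $R\supseteq O$ be a henselian noetherian local domain of dimension $n\ge1$. Suppose that its residue field $k$ has a henselian valuation ring $O_k$, possibly $k$ itself, that contains the image of $O$ and has the image of $\pi$ in its maximal ideal. Then $\operatorname{Frac}R$ is $(n-1)$-admissible.*

*Proof.* (a) In an extension of valued fields, the transcendence degree of the residue extension is at most that of the field extension.

(b) Take for $A$ the valuation ring itself.

(c) Let $A\subseteq R$ be the preimage of $O_k$. It is local. It is henselian, because a simple residual root of a monic polynomial over $A$ lifts first to a simple root in $O_k$, and then to a root in $R$, which lies in $A$.

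Any $f_1,\dots,f_n\in\operatorname{Frac}R$ satisfy a polynomial relation over $R$ with a unit coefficient. Otherwise $\mathfrak q=\mathfrak m_RR[f_1,\dots,f_n]$ would be a nonzero prime with residue field $k(T_1,\dots,T_n)$. That contradicts the dimension inequality $\operatorname{ht}\mathfrak q+\operatorname{trdeg}_k\kappa(\mathfrak q)\le\dim R$ [Ma, Theorem 15.5].

Divide the relation by a coefficient whose image in $k$ has least valuation. This gives a relation over $A$ with one coefficient equal to 1. So if the $f_i$ lie in a valuation ring dominating $A$, their residues are algebraically dependent over $A/\mathfrak m_A$. ∎

For a field $F\supseteq K$, let $R_\pi(F)$ be the intersection of its $\pi$-valuation rings. For $f\in F$ put
$$C_f=F[T]\big/\big(\pi f^2(T^2-T)-1\big).$$
Let $\mathcal D(F)$ be the set of $f\in F$ for which $\Phi$ has a unimodular zero over $C_f$. This means that $\Phi(x)=0$ and $\sum x_ix_i'=1$ can be solved in $C_f$.

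The ring $C_0$ is zero, so $0\in\mathcal D(F)$. For $f\ne0$ the algebra $C_f$ has basis $1,T$. Expanding in this basis shows that $\mathcal D(F)$ is defined by an existential formula over $K$ that does not depend on $F$.

**Proposition 8.** *For every field $F\supseteq K$ we have $\mathcal D(F)\subseteq R_\pi(F)$. Equality holds if $F$ is $d$-admissible.*

*Proof.* Let $f\in\mathcal D(F)$, and suppose that $v(f)<0$ for a $\pi$-valuation $v$. Then $1/(\pi f^2)$ has positive value. So $T^2-T=1/(\pi f^2)$ has a root in the henselization $F^h$. The resulting homomorphism $C_f\to F^h$ gives $H(F^h)\ne\emptyset$. This contradicts (9), since the valuation on $F^h$ is again a $\pi$-valuation.

Now let $F$ be $d$-admissible and let $0\ne f\in R_\pi(F)$. Let $F'$ be a residue field of $C_f$. We claim that $F'$ has no $\pi$-valuation.

Such a valuation $v$ would restrict to a $\pi$-valuation of $F$, so $v(f)\ge0$. Then $v(T^2-T)=-v(\pi)-2v(f)<0$, and hence $2v(T)=-v(\pi)-2v(f)$. This is impossible, because the least positive value $v(\pi)$ is not divisible by 2.

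By Lemma 7(a) and Theorem B(b), $\Phi$ has a nontrivial zero over $F'$. Either $F'=C_f$, or $F'=F\subseteq C_f$. In both cases $f\in\mathcal D(F)$. ∎

*Proof of Theorem A.* Take $O=\mathbb Z_{(p)}$ and $\pi=p$. We use the compactness argument of [ADF, §3]. Say that a pair $(P,Q)$ of polynomials over $\mathbb Z_{(p)}$ *represents* $f\in F$ if
$$f=\frac{P(\gamma(g))}{1+pQ(\gamma(g))}$$
for some tuple $g$ in $F$, with $\gamma$ applied coordinatewise. For a fixed pair this is a first-order condition on $f$. By (1), the elements represented by some pair are exactly those of $R_p(F)$.

By Proposition 8, in every field of characteristic 0, every element of $\mathcal D(F)$ is represented by some pair. By the compactness theorem of first-order logic, finitely many pairs $(P_i,Q_i)$ suffice for all such fields and elements.

To merge these pairs, note that $\gamma(0)=0$ and that
$$c=\gamma(p)=\frac{p^{p-1}-1}{(p^p-p)^2-1}$$
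is a unit of $\mathbb Z_{(p)}$. With new variables $U_i$, put
$$P=c^{-1}\sum_iU_iP_i,\qquad Q=c^{-1}\sum_iU_iQ_i.$$
Substituting $\gamma(p)$ for $U_i$ and $\gamma(0)$ for the other new variables recovers $(P_i,Q_i)$. So the set represented by $(P,Q)$ lies between $\mathcal D(F)$ and $R_p(F)$.

The fields in Theorem A are $d$-admissible by Lemma 7. For them the two sets are equal by Proposition 8. ∎

The result extends to all the invariants $\pi_{\mathfrak p}^\tau$ of [ADF], whose notation we use in the next statement and its proof.

**Corollary 9.** *Let $K$ be a number field, $O$ its valuation ring at a finite prime $\mathfrak p$, and $\tau$ a relative type. For every $d$, the $(\mathfrak p,\tau)$-Pythagoras number is bounded on the class of $d$-admissible fields.*

*Proof.* Let $E_1,\dots,E_s$ be the finitely many extensions of $\hat K$ of relative type at most $\tau$. The proof of [ADF, Proposition 3.10] shows the following. If a diophantine family $\mathcal E$ over $K$ satisfies $\mathcal E(E_i)\subseteq O_{E_i}$ for all $i$, then there is $n$ with $\mathcal E(F)\subseteq R^\tau_{\mathfrak p,n}(F)$ for all $F\supseteq K$. So it suffices to find such a family with $R_{\mathfrak p}^\tau(F)\subseteq\mathcal E(F)$ for all $d$-admissible $F$.

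By Krasner's lemma, choose finite extensions $K_i/K$ with $K_i\otimes_K\hat K\cong E_i$. The integral closure $O_i$ of $O$ in $K_i$ is a discrete valuation ring, finite over $O$. Let $\pi_i$ be a uniformizer, and let $\mathcal D_i$ be the family of Proposition 8 for $O_i$.

Define $\mathcal E(F)$ to be the set of $f\in F$ that lie in $\mathcal D_i(F')$ for every $i$ and every field factor $F'$ of $F\otimes_KK_i$. Expanding the defining equations in $K$-bases of the $K_i$ shows that $\mathcal E$ is diophantine over $K$. The projection $E_i\otimes_KK_i\to E_i$ gives $\mathcal E(E_i)\subseteq\mathcal D_i(E_i)\subseteq O_{E_i}$.

Suppose that $F$ is $d$-admissible by means of $A$. The ring $AO_i\subseteq F'$ is a domain finite over $A$, hence henselian local. It makes $F'$ $d$-admissible over $O_i$. Every $\pi_i$-valuation of $F'$ restricts to a prime of $F$ of relative type at most $\tau$. Therefore $R_{\mathfrak p}^\tau(F)\subseteq R_{\pi_i}(F')=\mathcal D_i(F')$, as required. ∎

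## 7. Proof of Theorem C

Let $H$ be the hypersurface of Theorem B for $K=\hat K=k$. Since $H(k)=\emptyset$, the map $G_{k(H)}\to G_k$ has no continuous section [Koe, Proposition 2.4 and Remark 2.5].

For a finite Galois extension $E/k(H)$, let $L_E$ be the algebraic closure of $k$ in $E$. The restriction $\operatorname{Gal}(E/k(H))\to\operatorname{Gal}(L_E/k)$ is surjective, because $H$ is geometrically integral.

Let $\Sigma_E$ be the set of continuous lifts of $G_k\to\operatorname{Gal}(L_E/k)$ to $\operatorname{Gal}(E/k(H))$. It is finite, because $k$ has only finitely many extensions of each degree. An element of $\varprojlim\Sigma_E$ would be a section. Hence $\Sigma_E=\emptyset$ for some $E$. For this $E$ put
$$L=L_E,\qquad\Gamma=\operatorname{Gal}(E/k(H)).$$

Say that a field $F\supseteq k$ *solves the problem* if $G_F\to\operatorname{Gal}(L/k)$ lifts to $\Gamma$. This property passes to extension fields. By construction, $k(H)$ solves the problem and $k$ does not.

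*Claim: if $Y$ is a smooth integral $k$-variety, $k(Y)$ solves the problem, and $Y(F)\ne\emptyset$, then $F$ solves the problem.*

Complete $Y_F$ at an $F$-point. This embeds $k(Y)$ over $k$ into an iterated Laurent series field over $F$, and hence into the corresponding iterated Puiseux series field $F'$. So $F'$ solves the problem. The field $F'$ is henselian, with divisible value group and with residue field $F$ of characteristic 0. Hence $G_{F'}\to G_F$ is an isomorphism, which proves the claim.

If $X(k)=\emptyset$, then $H(k(X))\ne\emptyset$ by Theorem B(a). The claim with $Y=H$ and $F=k(X)$ shows that $k(X)$ solves the problem. If $X(k)\ne\emptyset$, the claim with $Y=X$ and $F=k$ shows that it does not. ∎
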